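\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cD}{\mathcal D}
\newcommand{\cW}{\mathcal W}
\newcommand{\cC}{\mathcal C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\bA}{\mathbf A}
\newcommand{\1}{\mathbf 1}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\trace}{\operatorname{trace}}

\begin{document}

\title[Rubio de Francia's conjecture and matrix weights]{Failure of Rubio de Francia's $A_1$ conjecture and sharp endpoint estimates with matrix weights}
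\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1985 Rubio de Francia conjectured that his square function for arbitrary disjoint frequency intervals is bounded in $L^2(w)$ for every $w\in A_1$. We disprove this, with weights whose $A_1$ characteristic is arbitrarily close to $1$.

We also find the exact rate of failure. For $n$ intervals the squared norm has order $(\log\log n)^\theta$ for scalar weights, where $\theta<1$ is a growth exponent of the weight, and order $\log n$ for $d\times d$ matrix weights, $d\ge2$. The same construction shows that the vector valued Rubio de Francia inequality in $L^2$ characterizes Hilbert spaces up to isomorphism.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Notation}
\begin{itemize}
\item[$LQ$] the interval with the same center as $Q$ and length $L|Q|$;
\item[$\cD$] the standard dyadic intervals in $\R$;
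\item[$\la f\ra_Q$] the mean value of $f$ on $Q$;
\item[$e(t)$] $\exp(2\pi it)$, a function on $\R$ or on $\T=\R/\Z$;
\item[$P_I$] the Fourier multiplier with symbol $\1_I$, on $\R$ or on $\T$;
\item[$M$] the uncentered Hardy--Littlewood maximal operator; $M_qf=(M|f|^q)^{1/q}$.
\end{itemize}
Inequalities between Hermitian matrices are inequalities between their quadratic forms.

\section{Motivations, definitions and results}

This paper grew out of the following question: what remains of the weighted theory built on sparse domination when the exponent of the local averages reaches the exponent of the space?

By a matrix weight we mean a locally integrable function $W$ on $\R$ whose values are a.e.\ positive definite $d\times d$ matrices. We put
\[
\|f\|_{L^2(W)}^2=\int (Wf,f)\,dx,\qquad
[W]_{\bA_2}=\sup_Q\big\|\la W\ra_Q^{1/2}\la W^{-1}\ra_Q^{1/2}\big\|^2 .
\]
Nazarov, Petermichl, Treil and Volberg \cite{NPTV} introduced convex body domination and used it to bound Calder\'on--Zygmund operators in $L^2(W)$ by $C[W]_{\bA_2}^{3/2}$. They asked whether matrix weights really behave worse than scalar ones, and whether scalar domination always extends to vector functions. Both questions have been answered. The exponent $3/2$ is sharp \cite{DPTV}, and so is its $L^p$ counterpart \cite{JQWX,BYY}. Sparse domination does imply convex body domination \cite{LL}.

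The $L^2$ estimates in \cite{NPTV} end with a sparse sum of $L^q$ averages, where $q<2$. This last step is not available for an operator whose sparse bound involves $L^2$ averages, and then even the scalar problem is unresolved. The basic example is the square function
\[
S_\cI f=\Big(\sum_{I\in\cI}|P_If|^2\Big)^{1/2},
\]
where $\cI$ is an arbitrary family of disjoint bounded intervals. It is a contraction in $L^2$. Rubio de Francia \cite{RdF} proved that it is bounded in $L^p(w)$ for $p>2$ and $w\in A_{p/2}$. In \cite[Section 6]{RdF} he conjectured the endpoint estimate
\begin{equation}\label{conj}
\int (S_\cI f)^2w\,dx\le C(w)\int|f|^2w\,dx\qquad\text{for all } w\in A_1,
\end{equation}
from which his theorem would follow by extrapolation. The estimate is classical for lacunary intervals and for intervals of equal length. Di Plinio, Fl\'orez-Amatriain, Parissis and Roncal \cite{DFPR} proved a pointwise sparse bound for $S_\cI$ with $L^2$ averages, and the weak type version of \eqref{conj}. They also proved \eqref{conj} for even, radially decreasing $A_1$ weights, and its Walsh analogue for all dyadic $A_1$ weights. See \cite{F} for recent Fefferman--Stein type estimates.

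Our main result is that the conjecture is false. The reason is that almost all the energy of $S_\cI f$ can lie on a set that has very small density when seen from the support of $f$.

\begin{thm}\label{t:main}
There exist a family $\cI$ of disjoint intervals, an open set $\Omega\subset\R$, and functions $f_k$ with $\|f_k\|_2=1$, such that
\[
\int_\Omega (S_\cI f_k)^2dx\to1,\qquad \sup_{\supp f_k}M\1_\Omega\to0 .
\]
Consequently, for every $0<\theta<1$ the operator $S_\cI$ is unbounded in $L^2(w_\theta)$, where $w_\theta=(M\1_\Omega)^\theta$. These weights belong to $A_1$, and $[w_\theta]_{A_1}\to1$ as $\theta\to0$.
\end{thm}

The next question is how badly \eqref{conj} fails, and here scalar and matrix weights part ways. Let $\|S_\cI\|_W^2$ be the best constant $C$ in
\[
\sum_{I\in\cI}\|P_If\|_{L^2(W)}^2\le C\|f\|_{L^2(W)}^2,\qquad f\in L^2\cap L^2(W).
\]
Let $[W]_{\bA_1}$ be the least $K$ such that $\la W\ra_Q\le KW(x)$ for every interval $Q$ and a.e.\ $x\in Q$. This quadratic form version of $A_1$ is the one that suits our problem, since it is necessary for a bound uniform in $\cI$. To see this, note that for $f$ supported on a unit interval Parseval's identity gives
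\[
\sum_{k\in\Z}|P_{[k,k+1)}f(x)|^2=\int|f(y)|^2\,\frac{\sin^2\pi(x-y)}{\pi^2(x-y)^2}\,dy ,
\]
and apply this and its dilates to scalar multiples of a fixed vector.

For $0<\theta\le1$ let $[W]_\theta$ be the least $K$ such that, for all intervals $Q$ and all $L\ge1$,
\begin{equation}\label{theta}
\la W\ra_Q\le KL^\theta\,W(x)\qquad\text{for a.e. }x\in LQ .
\end{equation}
Clearly $[W]_{\bA_1}=[W]_1\le[W]_\theta$. Every $\bA_1$ weight satisfies \eqref{theta} with some $\theta<1$, see Section \ref{s:known}.

\begin{thm}\label{t:rate}
Let $n\ge16$ and $0<\theta\le1$. If $\cI$ consists of at most $n$ intervals and $W$ is a $d\times d$ weight with $[W]_\theta\le K$, then
\begin{equation}\label{rate}
\|S_\cI\|_W^2\le C(d,K)\cdot
\begin{cases}(\log\log n)^\theta,& d=1,\\ \log n,& d\ge2.\end{cases}
\end{equation}
Both bounds are sharp for every $0<\theta<1$. Namely, there are $K(\theta)$ and $c(\theta)>0$ such that, for all $d$ and $n$, the reverse inequality with constant $c(\theta)$ holds for some $\cI$ with $\#\cI\le n$ and some $W$ with $[W]_\theta\le K(\theta)$.
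\end{thm}

Thus the passage from scalars to $2\times2$ matrices, which costs a factor $[W]_{\bA_2}^{1/2}$ for singular integrals, costs an exponential here. In the Walsh model the difference is qualitative: the scalar estimate is true and the $2\times2$ estimate is false, see Section \ref{s:walsh}.

Our construction also settles the endpoint case of a problem on Banach spaces. Let $\zeta_I$ be independent random variables, uniformly distributed on the unit circle; random signs give an equivalent definition. A complex Banach space $X$ has the property $\mathrm{LPR}_p$, $2\le p<\infty$, if
\begin{equation}\label{lpr}
\E\Big\|\sum_{I\in\cI}\zeta_IP_If\Big\|_{L^p(\R;X)}^2\le C\|f\|_{L^p(\R;X)}^2
\end{equation}
uniformly over finite disjoint families $\cI$. For intervals of equal length, this holds for all $p\ge2$ exactly when $X$ is a UMD space of type $2$ \cite{HTY}. It has been asked whether the same is true for arbitrary intervals, and whether $\mathrm{LPR}_p$ is independent of $p$; see \cite{PSX}. If $p=2$ is included, both answers are negative.

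\begin{thm}\label{t:lpr}
A Banach space has $\mathrm{LPR}_2$ if and only if it is isomorphic to a Hilbert space.
\end{thm}

Theorem \ref{t:main} and the scalar lower bound are proved in Section \ref{s:ex}. The matrix lower bound and Theorem \ref{t:lpr} are proved in Section \ref{s:vec}, and the upper bounds \eqref{rate} in Section \ref{s:upper}.

\section{The counterexample}\label{s:ex}

We first find a polynomial that is negligible on an arc, while one of its partial sums is concentrated at the center of that arc. This partial sum may carry only an exponentially small part of the energy. Repeating the step on exponentially many scales moves almost all the energy.

\subsection{How to get intervals from a torus}\label{s:torus}
Passing from $\T^m$ to the line along rapidly increasing frequencies is a classical device, used for example in \cite{Bo}. For a function $F$ of $t=(t_0,\dots,t_{m-1})\in\T^m$ and a large integer $\Lambda$, put
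\[
F_\Lambda(x)=F(x,\Lambda x,\dots,\Lambda^{m-1}x),\qquad x\in\R .
\]
For a set $\cE\subset\T^m$ we write $\cE_\Lambda$ for its preimage in $\R$ under the same map. Fix a Schwartz function $\varphi$ with $\|\varphi\|_2=1$ and $\supp\widehat\varphi\subset(-\frac12,\frac12)$.

Let $J$ be a finite interval of integers. An \emph{address} is a string $\alpha=(j;k_{j+1},\dots,k_{m-1})$ with $0\le j<m$ and $k_i\in\Z\setminus J$. Let $\Pi_\alpha$ be the Fourier projection on $\T^m$ onto the frequencies
\[
\{\mathbf n\in\Z^m:\ n_j\in J,\ n_i=k_i\text{ for all }i>j\},
\]
and define the interval
\[
I_\alpha=\sum_{i>j}k_i\Lambda^i+\big(\Lambda^j(\min J-\tfrac12),\ \Lambda^j(\max J+\tfrac12)\big).
\]

\begin{lm}\label{l:transfer}
Let $\cA$ be a finite set of addresses, and let $\Lambda\to\infty$.
\begin{enumerate}
\item[(i)] The intervals $I_\alpha$, $\alpha\in\cA$, are eventually disjoint.
\item[(ii)] If $F:\T^m\to\C^d$ has an absolutely convergent Fourier series, then
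\[
\|P_{I_\alpha}(\varphi F_\Lambda)-\varphi\,(\Pi_\alpha F)_\Lambda\|_{2}\to0 .
\]
\item[(iii)] If $H$ is a bounded Borel function on $\T^m$ that is continuous a.e., then $\int_\R|\varphi|^2H_\Lambda\to\int_{\T^m}H$.
\end{enumerate}
\end{lm}

\begin{proof}
(i) Take two different addresses, with $j\le j'$. If they differ at an index larger than $j'$, the distance between the two intervals is at least $(1-o(1))\Lambda^{j'+1}$. Otherwise $j<j'$, and $I_\alpha$ lies within $o(\Lambda^{j'})$ of the point $\sum_{i\ge j'}k_i\Lambda^i$. Since $k_{j'}\notin J$, this point is at distance at least $\Lambda^{j'}/2$ from $I_{\alpha'}$.

(ii) By dominated convergence it suffices to take $F(t)=e(\mathbf n\cdot t)$. The spectrum of $\varphi F_\Lambda$ then lies in $\sum_in_i\Lambda^i+(-\frac12,\frac12)$. For large $\Lambda$ this interval is contained in $I_\alpha$ if $\Pi_\alpha F=F$, and is disjoint from $I_\alpha$ if $\Pi_\alpha F=0$.

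(iii) The Fourier transform of $|\varphi|^2$ vanishes at nonzero integers, and for $\mathbf n\ne0$ the integer $\sum n_i\Lambda^i$ is eventually nonzero. So the images of the probability measure $|\varphi|^2dx$ on $\T^m$ converge weakly to Haar measure.
\end{proof}

\subsection{One scale}\label{s:one}
Let $U=(-\frac1{64},\frac1{64})\subset\T$. For an integer $L\ge1$ and $z=e(t)$, define
\[
g(t)=L^{-1/2}\sum_{k=0}^{L-1}z^k,\qquad
\Gamma(t)=(1-z)^L\sum_{k=0}^{L-1}\binom{L-1+k}{k}z^k .
\]
The second polynomial is familiar from the construction of wavelets \cite{Da}. We have $\|g\|_2=1$ and $|g(t)|^2\le 1/(4Lt^2)$ for $|t|\le\frac12$, so
\begin{equation}\label{dirichlet}
\int_{|t|<\delta}|g|^2\ge1-\frac1{2L\delta},\qquad 0<\delta<\tfrac12 .
\end{equation}

\begin{lm}\label{l:flat}
We have $|\Gamma|\le 8^L$ on $\T$ and $|\Gamma|\le2^{-L}$ on $U$. If $h$ has spectrum in $[0,L)$, then $h\Gamma$ has spectrum in $[0,3L)$, and $P_{[0,L)}(h\Gamma)=h$.
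\end{lm}

\begin{proof}
The sum in the definition of $\Gamma$ is a Taylor polynomial of $(1-z)^{-L}$. Hence $\Gamma=1+O(z^L)$ as a polynomial in $z$. Its degree is $2L-1$, and the statements about $h\Gamma$ follow. The binomial coefficients add up to $\binom{2L-1}{L}\le4^L$, so $|\Gamma|\le(4|1-z|)^L$. Finally, $|1-z|\le2\pi/64<1/8$ on $U$.
\end{proof}

\subsection{From one scale to many}
For an open arc $B\subset U$ define the following subsets of $\T^m$:
\[
\cE=\{t:\ t_j\notin U\text{ for all }j\},\qquad
\cO(B)=\bigcup_{j=0}^{m-1}\{t:\ t_j\in B,\ t_i\notin U\text{ for all }i<j\}.
\]
Note that disjoint arcs $B$ give disjoint sets $\cO(B)$.

\begin{lm}\label{l:amplify}
Let $u$ be a trigonometric polynomial with $\|P_Ju\|_2=1$, and let $L\ge1$. Put
\[
\eta=\|u\|_2^{-2},\qquad \gamma=\int_U|u|^2,\qquad m=\lceil L/\eta\rceil,\qquad F(t)=\prod_{j=0}^{m-1}\eta^{1/2}u(t_j).
\]
Let $\cA$ consist of all addresses whose entries $k_i$ lie in the spectrum of $u$. Then $\|F\|_2=1$, and
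\[
\int_{\T^m\setminus\cE}|F|^2\le2L\gamma,\qquad
\int_{\cO(B)}\sum_{\alpha\in\cA}|\Pi_\alpha F|^2\ge(1-2^{-L})(1-2L\gamma)\int_B|P_Ju|^2 .
\]
\end{lm}

\begin{proof}
Let $v=\eta^{1/2}u$. Then $\|v\|_2=1$, $\int_U|v|^2=\eta\gamma$, and $\sum_{k\notin J}|\widehat v(k)|^2=1-\eta$. Since $\eta\le1$, we have $L\le m\eta\le2L$. The first integral is at most $m\eta\gamma\le2L\gamma$.

For $\alpha=(j;k_{j+1},\dots,k_{m-1})$ we have
\[
\Pi_\alpha F=\prod_{i<j}v(t_i)\cdot\eta^{1/2}P_Ju(t_j)\cdot\prod_{i>j}\widehat v(k_i)e(k_it_i).
\]
Summing over the $k_i$ and then over $j$, we get
\[
\sum_{\alpha\in\cA}|\Pi_\alpha F|^2=\sum_{j=0}^{m-1}\eta(1-\eta)^{m-1-j}\,|P_Ju(t_j)|^2\prod_{i<j}|v(t_i)|^2 .
\]
Integrate the $j$th term only over the $j$th set in the definition of $\cO(B)$. The result is
\[
\eta(1-\eta)^{m-1-j}(1-\eta\gamma)^j\int_B|P_Ju|^2 .
\]
Here $(1-\eta\gamma)^j\ge1-2L\gamma$, and $\sum_j\eta(1-\eta)^{m-1-j}=1-(1-\eta)^m\ge1-2^{-L}$.
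\end{proof}

\begin{prop}\label{p:main}
Let $0<\tau,\e<1$. There exist a closed set $E\subset\R$, an open set $\Omega\subset\R$, a function $f$ supported on $E$ with $\|f\|_2=1$, and a family $\cI$ of at most $\exp\exp(C(\e)/\tau)$ disjoint intervals, such that
\[
M\1_\Omega\le2\tau\ \text{ on }E,\qquad \int_\Omega(S_\cI f)^2\ge1-\e .
\]
\end{prop}

\begin{proof}
Let $L=\lceil C_0(\e)/\tau\rceil$ with $C_0(\e)$ large. We apply Lemma \ref{l:amplify} with
\[
u=g\Gamma,\qquad J=\{0,\dots,L-1\},\qquad B=(-\tau/64,\tau/64).
\]
By Lemma \ref{l:flat}, $P_Ju=g$, $\gamma\le4^{-L}$ and $\eta\ge64^{-L}$. By \eqref{dirichlet}, $\int_B|g|^2\ge1-32/(L\tau)$. Moreover $m\le2L\,64^L$, so
\[
\#\cA\le(2L)^m\le\exp\exp(CL).
\]

Take a large $\Lambda\equiv1\pmod{64}$, and put $\cI=\{I_\alpha:\alpha\in\cA\}$, $E=\cE_\Lambda$, $\Omega=\cO(B)_\Lambda$ and $f_0=\varphi F_\Lambda$. By Lemmas \ref{l:transfer} and \ref{l:amplify}, if first $C_0(\e)$ and then $\Lambda$ are large enough, the numbers
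\[
\|f_0\|_2,\qquad \|\1_{\R\setminus E}f_0\|_2,\qquad \|\1_\Omega S_\cI f_0\|_2
\]
are as close as we wish to $1$, $0$ and $1$ respectively. Since $S_\cI$ is sublinear and contractive in $L^2$, the function $f=\1_Ef_0/\|\1_Ef_0\|_2$ satisfies $\int_\Omega(S_\cI f)^2\ge1-\e$.

It remains to look at the geometry. Call the components of $\{x:\Lambda^jx\in U\bmod1\}$ the gaps of level $j$. If $x$ is an endpoint of a gap of level $i<j$, then $\Lambda^jx\equiv\pm\frac1{64}\pmod1$, so $x$ lies in no gap of level $j$. Hence any two gaps are nested or disjoint. Therefore $\R\setminus E$ is the disjoint union of the maximal gaps $G$, and $\Omega$ is the union of the concentric intervals $\tau G$. In particular, $\Omega$ is open.

Let $Q$ be an interval containing a point of $E$. If $Q$ meets $\tau G$, it contains one of the two components of $G\setminus\tau G$. So
\[
|Q\cap\tau G|\le\frac{\tau}{\tau+(1-\tau)/2}\,|Q\cap G|\le2\tau|Q\cap G| .
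\]
Summing over $G$ gives $|Q\cap\Omega|\le2\tau|Q|$.
\end{proof}

\subsection{Proof of Theorem \ref{t:main} and of the scalar lower bound}
For $k\ge2$ apply Proposition \ref{p:main} with $\tau=\e=1/k$, obtaining $f_k$, $\Omega_k$ and $\cI_k$. Restrict $f_k$ and $\Omega_k$ to a long bounded open interval $T_k$ and renormalize $f_k$. If $T_k$ is long enough, we still have $\int_{\Omega_k}(S_{\cI_k}f_k)^2\ge1-2/k$.

We may modulate $f_k$ and shift $\cI_k$ accordingly, so we can assume that $\cI=\bigcup_k\cI_k$ is a disjoint family. We may also translate $f_k$, $\Omega_k$ and $T_k$ together. Do this inductively, so that
\[
\dist(T_k,T_l)\ge k\,2^l|\Omega_l|\qquad\text{for all }k\ne l .
\]
Then $M\1_{\Omega_l}\le2^{-l}/k$ on $\supp f_k$ for $l\ne k$. For $\Omega=\bigcup_l\Omega_l$ we get $M\1_\Omega\le3/k$ on $\supp f_k$, which proves the first statement.

Since $w_\theta=1$ on $\Omega$, we have $\|S_\cI\|^2_{w_\theta}\ge(1-2/k)(k/3)^\theta$ for every $k$. By Lemma \ref{l:CR} below, $w_\theta\in A_1$. For $\theta\le\frac12$, Jensen's inequality gives $[w_\theta]_{A_1}\le[w_{1/2}]_{A_1}^{2\theta}$, which tends to $1$. Theorem \ref{t:main} is proved.

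For the lower bound in Theorem \ref{t:rate} with $d=1$ we may assume that $n$ is large. Use Proposition \ref{p:main} with $\e=\frac12$ and $\tau=C(\frac12)/\log\log n$, so that $\#\cI\le n$. The weight $w=(M\1_\Omega)^\theta$ satisfies $[w]_\theta\le C(\theta)$ by Lemma \ref{l:CR}, and
\[
\|S_\cI\|_w^2\ge\tfrac12(2\tau)^{-\theta}\ge c(\log\log n)^\theta. \qquad\qed
\]

\section{From scalar to vector examples}\label{s:vec}

\subsection{A $2\times2$ weight}\label{s:matrix}
We prove the lower bound in Theorem \ref{t:rate} for $d=2$. For larger $d$ one adds an identity block. The weight is a diagonal weight sheared by a Cantor type function. Weights of this form were used by Bu, Yang and Yuan \cite{BYY} for singular integrals, following the counterexample in \cite{DPTV}.

Fix $0<\theta<1$ and put $\lambda=2^{\theta/2}$. Let $\beta=\1_{[1/2,3/4)}-\1_{[1/4,1/2)}$ on $\T$. For $t\in\T^m$ let $\nu(t)$ be the first $j$ with $\beta(t_j)=0$, and let $\nu(t)=m$ if there is no such $j$. Define $b$ and $W$ on $\T^m$ by
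\[
b(t)=\sum_{j<\nu(t)}\lambda^{-j}\beta(t_j),\qquad
(W(t)v,v)=\lambda^{2\nu(t)}|v_1-b(t)v_2|^2+|v_2|^2,\quad v\in\C^2 .
\]

\begin{lm}\label{l:W}
If $\Lambda$ is a multiple of $4$, then $[W_\Lambda]_\theta\le C(\theta)$, uniformly in $m$ and $\Lambda$.
\end{lm}

\begin{proof}
We drop the index $\Lambda$. Let $E_j=\{x:\nu(x)\ge j\}$. This set is a union of $\Lambda$-adic intervals of length $\Lambda^{-j}$. For $j<m$, the set $E_{j+1}$ consists of their middle halves. Fix an interval $Q'=LQ$, and let $j=\min_{Q'}\nu$.

If $j\ge1$, then $Q'\subset E_j$ lies in a single $\Lambda$-adic interval of length $\Lambda^{1-j}$. The functions $\beta(\Lambda^ix)$ with $i\le j-2$ are constant there. Hence, for any value of $j$, the oscillation of $b$ on $Q'$ is at most $2\sum_{i\ge j-1}\lambda^{-i}=C(\theta)\lambda^{-j}$. From
\[
|v_1-b(y)v_2|^2\le2|v_1-b(x)v_2|^2+2|b(x)-b(y)|^2|v_2|^2
\]
and $\nu(x)\ge j$ we obtain
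\begin{equation}\label{Wxy}
W(y)\le C(\theta)\,2^{\theta(\nu(y)-j)}\,W(x),\qquad x,y\in Q' .
\end{equation}

Next we claim that $|Q'\cap E_{j+k}|\le2^{3-k}|Q'|$. We may assume $k\ge2$ and $j+k\le m$. Let $R\subset E_{j+1}$ be a $\Lambda$-adic interval of length $\Lambda^{-j-1}$, and suppose that $Q'$ meets $R\cap E_{j+k}$. Then $Q'$ meets the middle half of $R$. It is not contained in $R$, by the choice of $j$, so $|Q'\cap R|\ge|R|/4$. Since $|R\cap E_{j+k}|=2^{1-k}|R|$, summation over $R$ proves the claim.

It follows that
\[
\la2^{\theta(\nu-j)}\ra_Q\le\sum_{k\ge0}2^{\theta k}\min(1,8L2^{-k})\le C(\theta)L^\theta .
\]
Averaging \eqref{Wxy} over $y\in Q$ finishes the proof.
\end{proof}

Let $u(t)=2\sin(4\pi t)\1_{[1/4,3/4)}(t)$. This function is Lipschitz, and
\[
\|u\|_2=1,\qquad \widehat u(0)=0,\qquad \beta u=|u|,\qquad \int_\T|u|=\frac2\pi,\qquad \sum_k|k|\,|\widehat u(k)|^2\le\frac{\|u'\|_2}{2\pi}=2 .
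\]
Define $F=(F_1,F_2)$ by
\[
F_2(t)=\prod_{i=0}^{m-1}u(t_i),\qquad F_1(t)=b(t)F_2(t)=\sum_{j=0}^{m-1}\lambda^{-j}|u(t_j)|\prod_{i\ne j}u(t_i).
\]
Its Fourier series converges absolutely, and $\int(WF,F)=\int|F_2|^2=1$.

Take $J=\{0\}$ and an address $\alpha=(j;k_{j+1},\dots,k_{m-1})$. The projection $\Pi_\alpha$ integrates in $t_j$. So it annihilates $F_2$, and all the terms of $F_1$ except the $j$th:
\[
\Pi_\alpha F_2=0,\qquad
\Pi_\alpha F_1=\frac2\pi\,\lambda^{-j}\prod_{i<j}u(t_i)\prod_{i>j}\widehat u(k_i)e(k_it_i).
\]
Wherever this does not vanish, $\nu\ge j$. Therefore
\begin{equation}\label{piece}
\int_{\T^m}(W\Pi_\alpha F,\Pi_\alpha F)\ge\frac4{\pi^2}\prod_{i>j}|\widehat u(k_i)|^2 .
\end{equation}

Let $\cA$ be the set of addresses with $\sum_i|k_i|\le4m$. The numbers $|\widehat u(k)|^2$ form a probability distribution on $\Z\setminus\{0\}$ with first absolute moment at most $2$. By Markov's inequality, for each fixed $j$ the products in \eqref{piece} with $\alpha\in\cA$ add up to at least $\frac12$. So the sum of the left sides over $\cA$ is at least $2m/\pi^2$. Also
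\[
\#\cA\le\sum_{r<m}2^{4m}\Big(\sum_{k\in\Z}2^{-|k|}\Big)^r\le48^m .
\]
The weights $W_\Lambda$ are bounded uniformly in $\Lambda$. Hence Lemma \ref{l:transfer} shows that, for a large multiple $\Lambda$ of $4$, the family $\cI=\{I_\alpha:\alpha\in\cA\}$ satisfies $\|S_\cI\|^2_{W_\Lambda}\ge m/\pi^2$. Taking $m=\lfloor\log n/\log48\rfloor$ gives the lower bound $c\log n$. \qed

\subsection{The Walsh model}\label{s:walsh}
The same weight gives a counterexample for Walsh series. Take $\Lambda=4$, restrict $W_\Lambda$ to $[0,1)$, and define $F$ as above with $u=\sqrt2\,\beta$. This $u$ has norm $1$ and is a combination of the Walsh--Paley functions $\mathsf w_1,\mathsf w_2,\mathsf w_3$. Also
\[
\mathsf w_{\sum k_i4^i}(x)=\prod_i\mathsf w_{k_i}(4^ix),\qquad 0\le k_i\le3 .
\]
Consider the disjoint frequency intervals $\sum_{i>j}k_i4^i+[0,4^j)$, where $k_i\in\{1,2,3\}$. The Walsh projections of $F_\Lambda$ onto them are given by the formulas above, with Walsh functions and coefficients in place of trigonometric ones, and with $\int|u|=2^{-1/2}$ in place of $2/\pi$. Their squared norms in $L^2(W_\Lambda)$ add up to at least $m/2$, while $\|F_\Lambda\|_{L^2(W_\Lambda)}=1$ and $[W_\Lambda]_{\bA_1}\le C(\theta)$. So the scalar Walsh theorem of \cite{DFPR} does not extend to $2\times2$ weights.

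\subsection{Proof of Theorem \ref{t:lpr}}
In a Hilbert space \eqref{lpr} with $p=2$ follows from Plancherel's theorem. Conversely, let $X$ have $\mathrm{LPR}_2$. By Kwapie\'n's theorem \cite{Kw}, a space of type $2$ and cotype $2$ is isomorphic to a Hilbert space. So it is enough to show that for all $x_1,\dots,x_N\in X$
\begin{equation}\label{cotype}
c\sum_l\|x_l\|^2\le\E\Big\|\sum_l\zeta_lx_l\Big\|^2\le C\sum_l\|x_l\|^2 .
\end{equation}

The right inequality is known \cite{HTY}, and we recall an argument. Approximating disjointly supported unit vectors in $L^2(\T)$ and modulating, find trigonometric polynomials $h_l$ with disjoint spectra such that
\[
\|h_l\|_2=1,\qquad \Big\|\sum_l h_lx_l\Big\|_{L^2(\T;X)}^2\le4\sum_l\|x_l\|^2 .
\]
Apply \eqref{lpr} to $\varphi\sum h_lx_l$ and the unit intervals centered at integers. The left side equals $\E\|\sum Z_lx_l\|^2$, where the variables $Z_l=\sum_k\zeta_k\widehat h_l(k)$ are independent and rotation invariant. Khinchin's inequality gives $\E|Z_l|\ge c$. By Jensen's inequality and the contraction principle, $\E\|\sum Z_lx_l\|^2\ge c^2\,\E\|\sum\zeta_lx_l\|^2$.

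For the left inequality in \eqref{cotype}, choose disjoint open arcs $B_1,\dots,B_N\subset U$ with centers $s_l$. With $g$ and $\Gamma$ from Section \ref{s:one}, put
\[
u(t)=\Gamma(t)\sum_{l=1}^Ne(3Llt)\,g(t-s_l),\qquad J_l=3Ll+\{0,\dots,L-1\}.
\]
Lemma \ref{l:flat} gives $P_{J_l}u(t)=e(3Llt)g(t-s_l)$ and $\int_U|u|^2\le N4^{-L}$. Apply Lemma \ref{l:amplify} to each pair $J_l,B_l$. The number $m$ and the function $F$ do not depend on $l$. Take first $L$ and then $\Lambda$ large, and use \eqref{dirichlet} and Lemma \ref{l:transfer}. We obtain one function $f=\varphi F_\Lambda$ with compact spectrum, $N$ finite disjoint families $\cI_l$, and pairwise disjoint sets $\Omega_l=\cO(B_l)_\Lambda$, such that
\[
\|f\|_2^2\le2,\qquad \int_{\Omega_l}(S_{\cI_l}f)^2\ge\frac12,\qquad l=1,\dots,N .
\]
Choose $T$ so that the spectrum of $f$ and all these intervals lie in $(-T/2,T/2)$. For unimodular numbers $\xi_l$, apply \eqref{lpr} to
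\[
\mathbf f(x)=f(x)\sum_l\xi_l\,e(lTx)\,x_l,\qquad \cI=\bigcup_l(\cI_l+lT).
\]
For $I\in\cI_l$ we have $P_{I+lT}\mathbf f(x)=\xi_le(lTx)P_If(x)\,x_l$. At a point $x\in\Omega_l$, average out the random variables attached to the other families. By Jensen's inequality,
\[
\E\Big\|\sum_{I\in\cI}\zeta_IP_I\mathbf f(x)\Big\|^2\ge(S_{\cI_l}f(x))^2\|x_l\|^2 .
\]
Hence $\frac12\sum\|x_l\|^2\le C\|\mathbf f\|_{L^2(\R;X)}^2$. The average of $\|\mathbf f\|_{L^2(\R;X)}^2$ over all $\xi_l$ is $\|f\|_2^2\,\E\|\sum\zeta_lx_l\|^2$, and \eqref{cotype} follows. \qed

\section{Some known facts about $A_1$ and $\bA_2$ weights}\label{s:known}

\subsection{Scalar weights}
The following is the Coifman--Rochberg lemma, with the dependence on $L$ recorded.

\begin{lm}\label{l:CR}
Let $0<\theta<1$, and let $h\ge0$ satisfy $0<Mh<\infty$ a.e. Then $[(Mh)^\theta]_\theta\le C(\theta)$.
\end{lm}

\begin{proof}
Let $x\in LQ$. By Kolmogorov's inequality,
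\[
\big\la M(h\1_{3Q})^\theta\big\ra_Q\le C(\theta)\la h\ra_{3Q}^\theta\le C(\theta)\big(L\,Mh(x)\big)^\theta .
\]
An interval $R$ that meets both $Q$ and $\R\setminus3Q$ has length at least $|Q|$. So $R\cup LQ$ is an interval of length at most $2L|R|$, and it contains $x$. Hence $M(h\1_{\R\setminus3Q})\le2L\,Mh(x)$ on $Q$.
\end{proof}

\subsection{Matrix weights}
Let $[W]_{\bA_1}\le K$. The scalar weights $w_v=(Wv,v)$ are in $A_1$ uniformly in $v\neq0$. So they satisfy the reverse H\"older inequality $\la w_v^r\ra_Q^{1/r}\le2\la w_v\ra_Q$ with some $r=r(K)>1$; see \cite[Section 4]{NPTV}. Then
\[
\la w_v\ra_Q\le L^{1/r}\la w_v^r\ra_{LQ}^{1/r}\le2L^{1/r}\la w_v\ra_{LQ},
\]
which shows that $[W]_{1/r}\le2K$.

Inverting the $\bA_1$ inequality and averaging gives $\la W^{-1}\ra_Q\le K\la W\ra_Q^{-1}$. Thus $[W]_{\bA_2}=[W^{-1}]_{\bA_2}\le K$, and we can apply the following theorem to both $W$ and $W^{-1}$.

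\begin{thm}[{\cite[Theorem 1.1]{NPTV}}]\label{t:NPTV}
A Calder\'on--Zygmund operator has norm at most $C[W]_{\bA_2}^{3/2}$ in $L^2(W)$. The constant $C$ depends only on $d$, the unweighted $L^2$ norm of the operator, and its kernel constants.
\end{thm}

Multiplication by $e(ax)$ is an isometry of $L^2(W)$. So the theorem also applies to modulated operators. In particular, the projections $P_I$ are uniformly bounded.

\section{Weighted estimates of the square function}\label{s:upper}

In this section $\#\cI\le n$, $[W]_\theta\le K$, $f\in L^2\cap L^2(W)$, and constants may depend on $d$ and $K$. Define $q\in[\frac32,2)$ by
\[
\frac1q=\frac12+\frac1{6\log n}.
\]
For $1<p\le2$ we have $\|Mh\|_p^p\le C(p-1)^{-1}\|h\|_p^p$. Taking $p=2/q$, we get
\begin{equation}\label{Mq}
\|M_qh\|_2^2\le C\log n\,\|h\|_2^2 .
\end{equation}
The point of this choice is that $n^{1/q-1/2}$ is bounded. This factor is the usual price for working with $n$ frequencies below $L^2$, compare \cite{NOT}.

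\subsection{Reduction to a dyadic sum}
As in \cite{RdF}, we begin with a Whitney decomposition. Split the interior of each $I\in\cI$ into the maximal dyadic intervals $\omega$ with $\dist(\omega,\R\setminus I)\ge|\omega|$. Let $\cW$ be the family of all these $\omega$. Assigning each $\omega$ to a nearest endpoint $a$ of its interval $I$, we divide $\cW$ into at most $2n$ \emph{clusters}, two for each $I$. In the cluster of $a$,
\[
|\omega|\le\dist(a,\omega)\le3|\omega| .
\]
Thus $\cW$ has at most $6n$ intervals of any given length, and the intervals $2\omega$ have bounded overlap.

Let $c_\omega$ be the center of $\omega$, and let $\ell_\omega=1/|\omega|$. For $\phi\in L^1(\R)$ and $Q\in\cD$ put
\[
\phi_\omega(x)=\ell_\omega^{-1}\phi(x/\ell_\omega)\,e(c_\omega x),\qquad
a_Q^\phi(g)=\sum_{\omega\in\cW:\ \ell_\omega=|Q|}\int_Q|\phi_\omega*g|^2 .
\]
Call $\phi$ \emph{admissible} if $\1_{[-1/2,1/2]}\le\widehat\phi\le\1_{[-1,1]}$. In that case, by bounded overlap,
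\begin{equation}\label{bessel}
\sum_{Q\in\cD}a_Q^\phi(g)=\sum_{\omega\in\cW}\|\phi_\omega*g\|_2^2\le C\|g\|_2^2 .
\end{equation}
We fix one admissible Schwartz function $\psi$.

\begin{lm}\label{l:reduce}
For every admissible $\phi$, with a constant independent of $\phi$,
\[
\sum_{I\in\cI}\|P_If\|_{L^2(W)}^2\le C\sum_{Q\in\cD}a_Q^\phi\big(\la W\ra_Q^{1/2}f\big).
\]
\end{lm}

\begin{proof}
Let $\cC$ be a finite subset of the cluster of $a$. The symbols $\sum_{\omega\in\cC}\pm\widehat{\psi_\omega}(\xi+a)$ satisfy the Mikhlin estimates of all orders, uniformly in $\cC$ and in the signs. Apply Theorem \ref{t:NPTV} with the weight $W^{-1}$ and average over the signs:
\[
\sum_{\omega\in\cC}\|\psi_\omega*h\|^2_{L^2(W^{-1})}\le C\|h\|^2_{L^2(W^{-1})} .
\]
By duality, $\|\sum_\cC\psi_\omega*g_\omega\|^2_{L^2(W)}\le C\sum_\cC\|g_\omega\|^2_{L^2(W)}$. Take $g_\omega=P_\omega f$, so that $\psi_\omega*g_\omega=g_\omega$, and exhaust the two clusters of each $I$. Fatou's lemma gives
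\[
\sum_{I\in\cI}\|P_If\|_{L^2(W)}^2\le C\sum_{\omega\in\cW}\|P_\omega f\|_{L^2(W)}^2 .
\]
Let $f_\omega=\phi_\omega*f$. Then $P_\omega f=P_\omega(\psi_\omega*f_\omega)$. By the boundedness of $P_\omega$ and the Cauchy--Schwarz inequality,
\[
\|P_\omega f\|_{L^2(W)}^2\le C\iint|\psi_\omega(x-y)|\,\big(W(x)f_\omega(y),f_\omega(y)\big)\,dx\,dy .
\]
If $y\in Q\in\cD$ and $|Q|=\ell_\omega$, then
\[
\int|\psi_\omega(x-y)|W(x)\,dx\le C\sum_{k\ge0}2^{-k}\la W\ra_{2^kQ}\le CK\la W\ra_Q .
\]
Summing over $Q$ and $\omega$ proves the lemma.
\end{proof}

\subsection{A sparse estimate for matrix weights}
We prove the bound $C\log n$ in \eqref{rate}. Write $a_Q=a_Q^\psi$ and $h=|W^{1/2}f|$, and assume $f\neq0$.

\begin{lm}\label{l:local}
For $R\in\cD$ let
\[
\lambda_R=\inf_RM_qh,\qquad
T_R=\sum_{Q\in\cD,\ Q\subset R}a_Q\big(\la W\ra_R^{1/2}f\big)\frac{\1_Q}{|Q|}.
\]
There is a constant $C_1$ such that $|\{T_R>C_1\lambda_R^2\}|\le|R|/4$.
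\end{lm}

\begin{proof}
For a Schwartz function $\phi$ with $\supp\widehat\phi\subset[-1,1]$, put
\[
G^\phi g(x)=\Big(\sum_{\omega\in\cW}\int_{-1}^1|\phi_\omega*g(x+s\ell_\omega)|^2ds\Big)^{1/2}.
\]
This is the norm of a linear operator with values in a Hilbert space. It is bounded in $L^2$ by bounded overlap. Consider the part that corresponds to the cluster of $a$. There $|c_\omega-a|\ell_\omega\le4$. So after removing the modulation $e(ax)$, this part is a convolution whose kernel has norm at most $C/|x|$ and derivative of norm at most $C/x^2$. By vector valued Calder\'on--Zygmund theory it is bounded in $L^{3/2}$. Adding the clusters, we get $\|G^\phi g\|_{3/2}\le Cn\|g\|_{3/2}$. The Riesz--Thorin theorem with parameter $1/\log n$ now gives
\begin{equation}\label{Gq}
\|G^\phi g\|_q\le C(\phi)\|g\|_q .
\end{equation}

Let $c_R$ be the center of $R$, let $\rho(y)=1+(y-c_R)^2/|R|^2$, and put $g=\rho^{-1}\la W\ra_R^{1/2}f$. With $\psi^i(t)=t^i\psi(t)$, Taylor's formula for the quadratic polynomial $\rho$ yields
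\[
\psi_\omega*(\rho g)(x)=\sum_{i=0}^2\frac{(-\ell_\omega)^i\rho^{(i)}(x)}{i!}\,(\psi^i)_\omega*g(x).
\]
The coefficients are bounded by $2$ when $x\in R$ and $\ell_\omega\le|R|$. Hence $T_R^{1/2}\le C\sum_{i=0}^2G^{\psi^i}g$.

By \eqref{theta}, $\la W\ra_R\le C\rho(y)^{1/2}W(y)$ for a.e.\ $y$. So $|g|\le C\rho^{-3/4}h$. Since $q\ge\frac32$, it follows that $\|g\|_q^q\le C|R|\lambda_R^q$. Now apply \eqref{Gq} and Chebyshev's inequality.
\end{proof}

We use a stopping time of the kind that was applied to the matrix weighted dyadic square function in \cite{HPV}. Given $R\in\cD$, select the maximal dyadic $Q\subset R$ for which at least one of the following holds:
\[
\sum_{Q'\in\cD:\ Q\subset Q'\subset R}\frac{a_{Q'}(\la W\ra_R^{1/2}f)}{|Q'|}>C_1\lambda_R^2,\qquad
\trace\big(\la W\ra_R^{-1}\la W\ra_Q\big)>4d .
\]
The intervals satisfying the first condition cover at most $|R|/4$, by Lemma \ref{l:local}. The same holds for the second condition, because the nonnegative function $\trace(\la W\ra_R^{-1}W)$ has mean $d$ on $R$. So the part $E_R$ of $R$ outside the selected intervals satisfies $|E_R|\ge|R|/2$.

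Let $\mathcal F(R)$ consist of the dyadic $Q\subset R$ that are not contained in a selected interval. For these $Q$ we have $\la W\ra_Q\le4d\la W\ra_R$. Since the first condition also fails for all of them,
\[
\sum_{Q\in\mathcal F(R)}a_Q\big(\la W\ra_Q^{1/2}f\big)\le4d\int\sum_{Q\in\mathcal F(R)}a_Q\big(\la W\ra_R^{1/2}f\big)\frac{\1_Q}{|Q|}\le4dC_1\lambda_R^2|R| .
\]
Start from all dyadic intervals of length $2^k$, and repeat the construction in each selected interval. We get a sparse family $\mathcal S$ with disjoint sets $E_R$, and every dyadic $Q$ with $|Q|\le2^k$ belongs to exactly one $\mathcal F(R)$, $R\in\mathcal S$. Therefore, by \eqref{Mq},
\[
\sum_{|Q|\le2^k}a_Q\big(\la W\ra_Q^{1/2}f\big)\le C\sum_{R\in\mathcal S}\lambda_R^2|E_R|\le C\|M_qh\|_2^2\le C\log n\,\|f\|_{L^2(W)}^2 .
\]
Let $k\to\infty$ and use Lemma \ref{l:reduce}. \qed

\subsection{A better estimate for scalar weights}
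For $d=1$ we can sort both the intervals and the function by the size of the weight $w=W$. We also adapt $\phi$ to $n$. Let $N=3+\lceil\log\log n\rceil$, let $\mu$ be the uniform probability measure on $[-\frac1{4N},\frac1{4N}]$, and define $\phi$ by
\[
\widehat\phi=\1_{[-3/4,3/4]}*\mu^{*N}.
\]
This function is admissible, and $|\phi(t)|\le2(N/|t|)^N$. From now on $a_Q=a_Q^\phi$.

\begin{lm}\label{l:far}
Let $g\in L^2$ and $L\ge16N$. If $\mathcal Q\subset\cD$ and $g=0$ a.e.\ on $LQ$ for every $Q\in\mathcal Q$, then
\[
\sum_{Q\in\mathcal Q}a_Q(g)\le CL^{-2}\|g\|_2^2 .
\]
\end{lm}

\begin{proof}
We may assume $g\ne0$. Let $x\in Q\in\mathcal Q$, let $\ell=|Q|$, and put $r=\dist(x,\supp g)/\ell$, where the support is the essential one. Then $r\ge L/4\ge4N$. For $\ell_\omega=\ell$,
\[
\phi_\omega*g(x)=\int_{|t|\ge r}\phi(t)\,g(x-\ell t)\,e(\ell c_\omega t)\,dt .
\]
The numbers $\ell c_\omega$ are distinct elements of $\Z+\frac12$, and there are at most $6n$ of them. Split the domain of integration into the unit intervals $\pm[r+i,r+i+1]$, $i\ge0$. The $L^q$ norm of $g(x-\ell t)$ on such an interval is at most $C(r+i)M_qg(x)$. H\"older's inequality in $\omega$, followed by the Hausdorff--Young inequality on each unit interval, gives
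\begin{align*}
\Big(\sum_{\ell_\omega=\ell}|\phi_\omega*g(x)|^2\Big)^{1/2}
&\le C(6n)^{1/q-1/2}\sum_{i\ge0}\Big(\frac N{r+i}\Big)^N(r+i)\,M_qg(x)\\
&\le Cr^2\Big(\frac Nr\Big)^NM_qg(x)\le\frac{C2^{-N}}r\,M_qg(x).
\end{align*}
In the last step we used $r^2(N/r)^N\le N^34^{3-N}/r$.

For fixed $x$, the values of $r$ that occur belong to a geometric progression with ratio $2$, and they are at least $L/4$. Squaring, summing over $Q\ni x$, integrating in $x$, and using \eqref{Mq}, we get
\[
\sum_{Q\in\mathcal Q}a_Q(g)\le C4^{-N}L^{-2}\|M_qg\|_2^2\le C4^{-N}\log n\;L^{-2}\|g\|_2^2 .
\]
Finally, $4^{-N}\log n\le1$.
\end{proof}

For $j,k,s\in\Z$ put
\[
f_j=f\1_{\{2^j\le w<2^{j+1}\}},\qquad
\cD_k=\{Q\in\cD:2^k\le\la w\ra_Q<2^{k+1}\},\qquad
L_s=(2^{s-1}/K)^{1/\theta}.
\]
Let $s_0$ be the least integer with $L_{s_0}\ge16N$. Then $2^{s_0}\le4K(16N)^\theta$. For $Q\in\cD_k$ we write
\[
f=\sum_{j>k-s_0}f_j+\sum_{s\ge s_0}f_{k-s}.
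\]
The contribution of the first sum is estimated by \eqref{bessel} and the disjointness of the supports of the $f_j$:
\[
\sum_k2^{k+1}\sum_{Q\in\cD_k}a_Q\Big(\sum_{j>k-s_0}f_j\Big)\le C\sum_k2^{k}\sum_{j>k-s_0}\|f_j\|_2^2\le C2^{s_0}\|f\|_{L^2(w)}^2 .
\]
Now let $s\ge s_0$ and $Q\in\cD_k$. By \eqref{theta}, $w\ge2^k/(KL_s^\theta)=2^{k-s+1}$ a.e.\ on $L_sQ$, so $f_{k-s}$ vanishes a.e.\ there. Lemma \ref{l:far} gives
\[
\sum_k2^{k+1}\sum_{Q\in\cD_k}a_Q(f_{k-s})\le CL_s^{-2}\sum_k2^k\|f_{k-s}\|_2^2\le C2^sL_s^{-2}\|f\|_{L^2(w)}^2\le CL_s^{-1}\|f\|_{L^2(w)}^2 ,
\]
because $2^s=2KL_s^\theta\le2KL_s$. Each $a_Q^{1/2}$ is a continuous Hilbert seminorm on $L^2$, and $L_{s+1}\ge2L_s$. So by Minkowski's inequality
\[
\Big(\sum_{Q\in\cD}\la w\ra_Qa_Q(f)\Big)^{1/2}\le C\Big(2^{s_0/2}+\sum_{s\ge s_0}L_s^{-1/2}\Big)\|f\|_{L^2(w)}\le CN^{\theta/2}\|f\|_{L^2(w)} .
\]
Together with Lemma \ref{l:reduce}, this proves \eqref{rate} for $d=1$ and completes the proof of Theorem \ref{t:rate}. \qed

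\section{Some remarks}
\begin{enumerate}
\item[(i)] Enlarging the weight on the right does not save the conjecture. By Theorem \ref{t:main}, the inequality
\[
\int(S_\cI f)^2v\le C\int|f|^2M_rv
\]
fails for every $r<\infty$, already for $v=\1_\Omega$. It fails for every Orlicz maximal operator $M_\Phi$ with a finite Young function $\Phi$, since $M_\Phi\1_\Omega=1/\Phi^{-1}(1/M\1_\Omega)$. For families of $n$ intervals and $1<r<\infty$, the best constant in the displayed inequality is comparable to $(\log\log n)^{1/r}$. The lower bound is Proposition \ref{p:main}. The upper bound is Theorem \ref{t:rate} applied to $M_rv\ge v$, with the help of Lemma \ref{l:CR}.

\item[(ii)] The two examples work for different reasons. The scalar one needs a partial sum that is large where the function itself is negligible, and this is expensive. The matrix one exploits the shear, which gives a fixed gain at every scale without any such cancellation.

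\item[(iii)] We have not described the individual weights for which \eqref{conj} holds for all $\cI$. By Theorem \ref{t:main} they form a proper subclass of $A_1$. Nor have we tried to optimize the dependence on $K$ and $d$ in \eqref{rate}.
\end{enumerate}

\end{document}
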